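\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\VV}{\mathscr{V}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\KK}{\mathscr{K}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\II}{\mathscr{I}}
\newcommand{\JJ}{\mathscr{J}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\gc}{\mathfrak{c}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\prk}{p\text{-}\mathrm{rank}\,}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
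\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\per}{per}

\title{On the $p$-dimension of fields and the period--index problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $F$ be a field and $p$ a prime number. We write $\dim_p(F)$ for the
$p$-dimension of $F$ in the sense of K.~Kato \cite{Kato}. It is the
cohomological $p$-dimension when $p$ is invertible in $F$. In characteristic
$p$ it is equal to the $p$-rank $\log_p[F:F^p]$, or exceeds it by one.
O.~Gabber and F.~Orgogozo proved in \cite{GO} that an excellent henselian
local domain $A$, with residue field $k$ of characteristic $p$ and fraction
field $K$, satisfies
\begin{equation}\label{GO}
\dim_p(K)=\dim(A)+\dim_p(k).
\end{equation}

Behind this formula stand the theorems of Tsen and Lang \cite{Lang}, which are
Diophantine: the cohomology vanishes because forms in many variables have
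zeros. One would like to go in the other direction (cf.\ \cite{KK}), and to
bound in terms of $\dim_p(K)$ the size of the anisotropic objects over $K$.
The two standard tests are the \emph{$u$-invariant} $u(K)$, the supremum of
the dimensions of anisotropic quadratic forms, and the \emph{period--index
problem}, which asks for an exponent $B$ such that $\ind(\alpha)$ divides
$\per(\alpha)^B$ for all $p$-primary classes $\alpha\in\Br(K)$. No formal
argument can give such bounds, since A.~Merkurjev has constructed fields of
cohomological dimension $2$ with arbitrarily large $u$-invariant \cite{Merk}.
Our aim is to establish them for the fields of \eqref{GO}, in every dimension
and for every residue field.

\begin{thm}\label{main}
Let $A$ be an excellent henselian local domain of residue characteristic
$p>0$, whose fraction field $K$ has characteristic zero. Assume that
$\dim_p(K)$ is finite. Let $E/K$ be a finitely generated extension of
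transcendence degree $m\ge0$, and put
$$n=\dim_p(K)+m,\qquad B=(3p)^{20n}.$$
\begin{enumerate}
\item[(i)] For every $\alpha\in\Br(E)$ of $p$-power period, $\ind(\alpha)$
divides $\per(\alpha)^B$.
\item[(ii)] If $p=2$, then $u(E)<B$.
\item[(iii)] Every element of $K_2(E)/p$ is a sum of a number of symbols
bounded in terms of $p$ and $n$.
\item[(iv)] Any $r$ forms of degrees between $1$ and $e$ over $E$ have a
common nontrivial zero in an extension of degree prime to $p$, once the number
of variables exceeds a bound depending only on $p,n,r,e$.
\end{enumerate}
If on the contrary $\dim_p(K)$ is infinite, then \textup{(i)} fails over
$K(\mu_p)$ for every integer $B$, and $u(K)=\infty$ when $p=2$.
\end{thm}

All of this comes from a statement on diagonal forms, in which $A$ need be
neither local nor excellent. Denote by $u_d(F)$ the supremum of the integers
$N$ for which some form $a_1X_1^d+\dots+a_NX_N^d$ over $F$ has no nontrivial
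zero. In characteristic zero, $u_2=u$.

\begin{dfn}\label{delta}
Let $A$ be a noetherian domain of characteristic zero such that the pair
$(A,pA)$ is henselian, and let $E$ be a finitely generated extension of
$\Frac A$ of transcendence degree $m$. We put
$$\delta(E/A)=m+\sup_{\gp\ni p}\big(\dim A_\gp+\prk\kappa(\gp)\big),$$
where $\gp$ runs over the prime ideals of $A$ containing $p$.
\end{dfn}

\begin{thm}\label{diag}
Let $A$ and $E$ be as in \ref{delta}, let $\delta=\delta(E/A)$, and let $d>1$
be a power of $p$.
\begin{enumerate}
\item[(i)] One has $u_d(E)\ge d^{\,\delta}$.
\item[(ii)] If $\delta$ is finite, then $u_d(E)$ is finite and bounded in
terms of $d$ and $\delta$.
\item[(iii)] If $\delta$ is finite, then $E$ has a finite extension $E'$ of
degree prime to $p$ with $u_p(E')<(3p)^{20\delta}$.
\end{enumerate}
\end{thm}

For $p=2$, Springer's theorem on extensions of odd degree turns this into
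$$2^{\delta}\le u(E)<6^{20\delta}.$$
Besides the function fields over $\ZZ_p[[x_1,\dots,x_r]]$, the theorem covers
the fraction field of any affinoid domain of dimension $r$ over a complete
discretely valued field of mixed characteristic $(0,p)$ with residue field
$k$. There one takes for $A$ the unit ball of a Tate algebra in $r$ variables,
and $\delta=r+1+\prk k$.

Let us recall what was known. For a complete discretely valued field, bounds
in terms of the residual $p$-rank follow from Kato's work; see \cite{PS1},
\cite{BH}, \cite{Sri}. For function fields of curves over such a field, the
period--index bound at $p$ and the finiteness of the $u$-invariant in residue
characteristic $2$ are due to R.~Parimala and V.~Suresh (\cite{PS1},
\cite{PS2}). These are the results closest to ours: they treat the case
$\dim A=m=1$, with a far better period--index exponent. Away from the residue
characteristic, the two-dimensional theory is found in \cite{Saltman},
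\cite{CTOP}, \cite{HHK} and \cite{Hu1}, and the question for power series in
more variables is discussed in \cite{Hu2}. In arbitrary dimension, D.~Leep
computed the $u$-invariant of function fields over $p$-adic fields
\cite{Leep}, and E.~Matzri bounded the symbol length and the index over
$C_i$-fields \cite{Matzri}. Both rely on the Tsen--Lang count of coefficients,
which has no direct analogue for power series in several variables. We know of
no published proof of \ref{main}\,(i) or (ii), with any bound, for the
fraction field of $\ZZ_p[[x,y]]$.

We do not settle Lang's question whether the fraction field of a ring of
power series in $r$ variables over an algebraically closed field is $C_r$, nor
its counterpart in mixed characteristic. Our bounds are not sharp, and we have
made no attempt to lower the exponent $20$.

Here is an outline of the proof. In characteristic $p$ one has
$u_d(F)=[F:F^d]$, by linear algebra. In mixed characteristic a diagonal form
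of degree $d$ is still additive modulo $p$. A count of lengths then produces,
at any given valuation, a vector on which the form is divisible by $p^{1/2}$
relative to its largest term. Additivity lets us glue these vectors into a
single one that works at all valuations, and by iteration we gain any fixed
power of $p$. Such an approximate zero cannot be corrected by Hensel's lemma
directly, because it lives on a blow-up of $\Spec A$, which has coherent
cohomology. We remove this obstruction by superposing a bounded number of
approximate zeros, with coefficients of large degree chosen so that the
differential is nearly surjective on global sections. Both global steps
require that many terms of the form have the same size at each valuation. This
is arranged by a combinatorial argument on a toric variety. We use no
resolution of the singularities of $A$, no alteration and no algebraization.

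Several ingredients have classical models. Gaining $p$-adic precision by
grouping variables in blocks is the method of \cite{Brauer} and \cite{DL}.
Lemma \ref{toric} is a form of tropical compactification (\cite{BG},
\cite{Tevelev}), and Lemma \ref{position} is an avoidance lemma of the kind
found in \cite{GLL}. The differential used in \S\ref{exact} is the one that
governs Waring's problem for forms (cf.\ \cite{FOS}). The passage from
diagonal forms to symbols is Matzri's.

The text is arranged as follows. Section \ref{models} collects what we need
about models and valuations. The lower bound, which is easy, is proved in
\S\ref{lower}. For the upper bound we first construct approximate zeros
(\S\ref{approx}) and then exact ones (\S\ref{exact}). Theorem \ref{main} is
deduced in \S\ref{conseq}. An appendix (\S\ref{appendix}) gives the proof of
Matzri's lemma in the form in which we use it.

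\section{Models and valuations: reminders and complements}\label{models}

Until the end of \S\ref{exact}, $A$ and $E$ are as in \ref{delta}. Since $p$
lies in the Jacobson radical of $A$, this ring is a $\ZZ_{(p)}$-algebra and
$\delta(E/A)\ge1$. Except in \S\ref{lower}, the letter $\delta$ denotes any
\emph{integer} with $\delta\ge\delta(E/A)$.

\subsection*{Models}
Let $\VV$ be the set of valuations $v$ of $E$, of any rank and up to
equivalence, whose ring $\OO_v$ contains $A$. The trivial valuation is
included. We give $\VV$ the topology generated by the sets
$\{v: f\in\OO_v\}$, for $f\in E$. By a theorem of Zariski, it is
quasi-compact.

A \emph{model} is an integral projective $A$-scheme $Y$ with function field
$E$. Every $v\in\VV$ has a centre on $Y$, and every point of $Y$ is the centre
of some $v\in\VV$. We denote by $\OO(1)$ an ample invertible sheaf on $Y$,
always regarded as a subsheaf of the constant sheaf $E$.

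By a \emph{module} we mean a nonzero finitely generated $A$-submodule
$\gb\subset E$, and $v(\gb)$ is the minimum of $v$ on $\gb$. Similarly, if
$\mathscr F\subset E$ is a nonzero coherent sheaf on a model, $v(\mathscr F)$
is the minimum of $v$ on the stalk of $\mathscr F$ at the centre of $v$. For a
Cartier divisor $C$ we put $v(C)=v(\OO(-C))$. Finitely many modules, or such
sheaves, generate invertible sheaves on a suitable blow-up. If
$\mathscr F'\subset\mathscr F$ are invertible and $y$ is the centre of $v$,
then $v(\mathscr F')=v(\mathscr F)$ if and only if
$\mathscr F'_y=\mathscr F_y$. In particular, if $\OO_Y+f\OO_Y$ is invertible,
then $f\in\OO_v$ if and only if $f\in\OO_{Y,y}$.

\begin{lmm}\label{dim}
\textup{(i)} If $A'\subset E$ is a finitely generated $A$-algebra and
$\gq\subset A'$ is a prime ideal containing $p$, then
$\dim A'_\gq+\prk\kappa(\gq)\le\delta$.

\textup{(ii)} Every model has dimension at most $\delta$.

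\textup{(iii)} The value group of every $v\in\VV$ has rational rank at most
$\delta$.
\end{lmm}

\begin{proof}
Let $\gp=\gq\cap A$, and let $t$ be the transcendence degree of
$\kappa(\gq)/\kappa(\gp)$. We have $\dim A'_\gq+t\le\dim A_\gp+m$
(\cite{Matsumura}, Theorem 15.5) and $\prk\kappa(\gq)=\prk\kappa(\gp)+t$. This
gives (i). The closed points of a model lie over maximal ideals of $A$, which
contain $p$, so (ii) follows. Finally, by Abhyankar's inequality
\cite{Abhyankar}, the rational rank of $v$ is at most $\dim A+m\le\delta$.
\end{proof}

\subsection*{Sections in general position}
The residue fields may be finite, so some care is needed to obtain sections
that all have the same degree.

\begin{lmm}\label{position}
Let $Y$ be a model and $R\ge1$ an integer.
\begin{enumerate}
\item[(i)] There are $e\ge1$ and nonzero sections
$h_1,\dots,h_R\in\Gamma(Y,\OO(e))$, at most $\delta$ of which vanish at any
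given point.
\item[(ii)] For $1\le j\le R$, let $\varphi_j:\KK_j\to\EE_j$ be a morphism
from a coherent sheaf to a vector bundle, and let $U_j$ be the open set of
points $y$ with $\varphi_j\otimes\kappa(y)\ne0$. There are an integer $M$ and
sections $s_j\in\Gamma(Y,\KK_j(M))$ such that, for every $y\in Y$,
$$\#\{j:\ y\in U_j\text{ and }\varphi_j(s_j)(y)=0\}\le2\delta.$$
Moreover $s_j\ne0$ whenever $U_j$ is not empty.
\end{enumerate}
\end{lmm}

\begin{proof}
Let $T\subset U_j$ be finite. For all large $M$, there is
$s\in\Gamma(Y,\KK_j(M))$ such that $\varphi_j(s)$ vanishes at no point of $T$.
Indeed, pick $y\in T$ outside the closure of $T'=T-\{y\}$, and let $\II$ be
the ideal of that closure. By induction there is a section that works for
$T'$. If it fails at $y$, add a section of $\II\KK_j(M)$ whose image does not
vanish at $y$. One exists because $\II\KK_j(M)$ is globally generated for
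large $M$.

Choose successively sections $s'_j\in\Gamma(Y,\KK_j(M_j))$, where $M_j$ may be
any sufficiently large integer, as follows. Write
$Z_i=\{y\in U_i:\varphi_i(s'_i)(y)=0\}$ and $Z_J=\bigcap_{i\in J}Z_i$, with
$Z_\varnothing=Y$. These sets are locally closed. We ask that $\varphi_j(s'_j)$
be nonzero at those generic points of the sets $Z_J$, for
$J\subset\{1,\dots,j-1\}$, which lie in $U_j$. As $U_j$ is open, every point
of $Z_J\cap Z_j$ is then a strict specialization of a point of $Z_J$. By
induction, $\dim\OO_{Y,y}\ge\#J$ for $y\in Z_J$. By \ref{dim}\,(ii), a point
therefore lies in at most $\delta$ of the $Z_j$.

Applying this to $\KK_j=\EE_j=\OO_Y$, and raising the sections to suitable
powers, we obtain (i). For (ii), take all the $M_j$ divisible by $e$, and put
$M=\max M_j$ and $s_j=s'_j\,h_j^{(M-M_j)/e}$.
\end{proof}

\subsection*{Monomial models}
The next lemma replaces the normal crossings divisor that a resolution of
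singularities would provide. It makes no regularity assertion.

\begin{lmm}\label{toric}
Let $\gb_1,\dots,\gb_R$ be modules. There are a model $Y$, effective Cartier
divisors $D_1,\dots,D_s$ on $Y$ and integers $b_{j\lambda}$ such that
$$\gb_j\OO_Y=\OO\Big(-\sum_\lambda b_{j\lambda}D_\lambda\Big)$$
for all $j$, and such that each point of $Y$ lies on at most $\delta$ of the
$D_\lambda$.
\end{lmm}

\begin{proof}
Let $f_1,\dots,f_t\in E^\times$ be a family containing a set of generators of
each $\gb_j$. For $u\in\ZZ^t$ write $f^u=\prod f_i^{u_i}$. By
\ref{dim}\,(iii), the subgroup $\Lambda_v=\{u:v(f^u)=0\}$ has rank at least
$t-\delta$. The condition $v(f^u)=0$ is open in $\VV$. By quasi-compactness,
there is therefore a finite subset $S\subset\ZZ^t$ such that $S\cap\Lambda_v$
spans a subgroup of rank at least $t-\delta$ for every $v$. Enlarge $S$ so
that it contains the basis vectors $e_i$ and their differences.

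The hyperplanes $u^\perp$, for nonzero $u\in S$, cut out a complete fan in
$\RR^t$. It is the normal fan of a zonotope, hence projective. Let $\Sigma$ be
a regular projective refinement (\cite{CLS}, Theorem 11.1.9), with primitive
ray generators $n_1,\dots,n_s$, and let $X_\Sigma$ be the associated toric
scheme over $\ZZ$. The $f_i$ define an $E$-point of its open torus. Take any
model $Y_0$, let $Y$ be the closure of $\Spec E$ in $Y_0\times X_\Sigma$, and
let the $D_\lambda$ be the inverse images of the boundary divisors of
$X_\Sigma$. Then
$$\operatorname{div}(f^u)=\sum_\lambda\langle u,n_\lambda\rangle D_\lambda.$$

Let $y\in Y$ be the centre of $v$. The $n_\lambda$ with $y\in D_\lambda$ span
a cone $\sigma$ of $\Sigma$, so they are linearly independent, and
$v(D_\lambda)>0$ for these $\lambda$. Each $u\in S$ is either nonnegative or
nonpositive on $\sigma$. If moreover $v(f^u)=0$, it follows that $u$ vanishes
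on $\sigma$. Hence $\dim\sigma\le\delta$.

Finally, the linear forms $e_i$ are totally ordered on $\sigma$. We may thus
take for $b_{j\lambda}$ the minimum of $\langle e_i,n_\lambda\rangle$ over the
chosen generators $f_i$ of $\gb_j$.
\end{proof}

\section{Lower bound for $u_d(E)$}\label{lower}

We prove \ref{diag}\,(i). Let $\gp\ni p$ be a prime ideal of height $h$, and
choose a chain of primes $0=\gp_0\subset\dots\subset\gp_h=\gp$ of length $h$.
By the Krull--Akizuki theorem, every finite extension of $\kappa(\gp_{i-1})$
has a discrete valuation whose residue field is finite over $\kappa(\gp_i)$.
Likewise, $E$ has a valuation with value group $\ZZ^m$ whose residue field is
finite over $\Frac A$. Composing these, we obtain a valuation $v$ of $E$ with
value group $\Gamma\simeq\ZZ^{m+h}$ and residue field $\kappa$ finite over
$\kappa(\gp)$.

Choose elements $\pi_\gamma\in E$ whose values represent $\Gamma/d\Gamma$, and
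finitely many units $u_\beta$ whose residues are linearly independent over
$\kappa^d$. Consider the form
$$\sum_\gamma\pi_\gamma\sum_\beta u_\beta X_{\gamma\beta}^d.$$
When its variables are not all zero, an inner sum is nonzero and has valuation
in $d\Gamma$. The nonzero outer terms thus have distinct valuations, and the
form is anisotropic. Therefore
$$u_d(E)\ge[\Gamma:d\Gamma]\,[\kappa:\kappa^d]
=d^{\,m+h+\prk\kappa(\gp)}.$$
It remains to take the supremum over $\gp$. \qed

\section{Upper bound for $u_d(E)$: approximate zeros}\label{approx}

We fix $d=p^a$ with $a\ge1$. Diagonal forms will have nonzero coefficients.

\begin{dfn}
Let $\theta\in\frac12\ZZ$ be nonnegative. An \emph{approximate zero of order
$\theta$} of $F=\sum_{i=1}^N a_iX_i^d$ is a nonzero vector $x\in E^N$ such
that
$$v(F(x))\ge\theta\,v(p)+\min_i v(a_ix_i^d)\qquad\text{for all }v\in\VV.$$
(The inequality is read in the divisible hull of the value group.)
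\end{dfn}

The goal of this section is the following statement.

\begin{prp}\label{approxprop}
Put $N_1=(16\delta+8)\,d^{3\delta}$. For every integer $r\ge1$, every diagonal
form of degree $d$ in $N_1^{\,r}$ variables over $E$ has an approximate zero
of order $r/2$.
\end{prp}

\subsection*{Balancing the terms}
At a single valuation, the pigeonhole principle lets us multiply $R$ given
elements by $d$-th powers so that at least $R/d^\delta$ of them have the least
value. This can be done at all valuations at once, with a small loss.

\begin{prp}\label{balance}
Let $\gb_1,\dots,\gb_R$ be modules. There are $x_1,\dots,x_R\in E^\times$ such
that, for every $v\in\VV$, the minimum of the $v(x_j^d\gb_j)$ is attained for
at least $R/d^\delta-2\delta$ indices $j$.
\end{prp}

\begin{proof}
Take $Y$, $D_\lambda$ and $b_{j\lambda}$ as in \ref{toric}. To each sequence
$w=(\lambda_1,\dots,\lambda_r)$ of distinct elements of $\{1,\dots,s\}$ we
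attach a set $S_w\subset\{1,\dots,R\}$ and, if $r\ge1$, an integer $c_w$ with
$$(r-1)d\le c_w<rd.$$
For the empty sequence, $S_w$ is the whole set. For $r\ge1$, the class of
$c_w$ modulo $d$ is one that occurs most often among the $b_{j\lambda_r}$ with
$j\in S_{(\lambda_1,\dots,\lambda_{r-1})}$, and $S_w$ consists of those among
these $j$ for which it occurs. Thus $\#S_w\ge R/d^r$.

For an ordering $w=(\lambda_1,\dots,\lambda_s)$ of all the indices, write
$w|r$ for its initial segment of length $r$, and put
$$C_w=\sum_{r=1}^s c_{w|r}D_{\lambda_r},\qquad
C_{j,w}=\sum_{r=1}^s\Big\lceil\frac{c_{w|r}-b_{j\lambda_r}}{d}\Big\rceil
D_{\lambda_r}.$$
Consider the subsheaves $\JJ=\sum_w\OO(-C_w)$ and
$\II_j=\sum_w\OO(-C_{j,w})$ of $E$, where $w$ runs over all orderings. For
every $v$ and every $j$ we have
\begin{equation}\label{ineq}
v(\gb_j)+d\,v(\II_j)\ge v(\JJ).
\end{equation}

We claim that, for each $v$, equality holds for at least $R/d^\delta$ indices.
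Let $\sigma$ be the set of $\lambda$ such that $D_\lambda$ contains the centre
of $v$. It has $r\le\delta$ elements. Given an ordering $w$, move the elements
of $\sigma$ to the front, keeping their relative order. If an element of
$\sigma$ keeps its position, then so do all the entries before it, and its
coefficient in $C_w$ is unchanged. Otherwise it moves to an earlier position,
and its coefficient decreases. So this operation does not increase $v(C_w)$.
Consequently $v(\JJ)=v(C_w)$ for some $w$ whose first $r$ entries form
$\sigma$. For $j\in S_{w|r}$, no rounding occurs in the first $r$ coefficients
of $C_{j,w}$, so that $v(\gb_j)+d\,v(C_{j,w})=v(C_w)$. This proves the claim.

Now blow up $Y$ so that the $\II_j$ become invertible, and apply
\ref{position}\,(ii) with $\KK_j=\EE_j=\II_j$. We get nonzero sections
$x_j$ of $\II_j(M)$. For every $v$ we have $v(x_j)\ge v(\II_j)+v(\OO(M))$,
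with equality for all but at most $2\delta$ indices. Hence
$v(x_j^d\gb_j)\ge v(\JJ)+d\,v(\OO(M))$ for all $j$, with equality for at least
$R/d^\delta-2\delta$ of them.
\end{proof}

\subsection*{The case of one valuation}

\begin{lmm}\label{local}
Let $v\in\VV$, and let $u_1,\dots,u_k$ be units of $\OO_v$, with
$k>2d^\delta$. There is $x\in\OO_v^k$, with one coordinate equal to $1$, such
that
$$2\,v\Big(\sum u_ix_i^d\Big)\ge v(p).$$
\end{lmm}

\begin{proof}
If $v(p)=0$, any basis vector will do. Assume $v(p)>0$. For $f\in\OO_v$ put
$$w(f)=\sup\{\gamma\in\QQ:\ v(f)\ge\gamma\,v(p)\}\in\RR_{\ge0}\cup\{\infty\}.$$
Then $w(fg)=w(f)+w(g)$, $w(f+g)\ge\min(w(f),w(g))$ and $w(p)=1$. Let $C$ be
the localization of $A[u_1,\dots,u_k]$ at the prime ideal $\{w>0\}$. The
function $w$ extends to $C$, and for $f,g\in C$ the inequality $w(f)>w(g)$
implies $v(f)>v(g)$. Let $h$ be the dimension of $C$ and $\rho$ the $p$-rank
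of its residue field. By \ref{dim}\,(i), $h+\rho\le\delta$.

For real $\gamma\ge0$, let $C_\gamma$ be the ideal $\{w\ge\gamma\}$ of $C$,
and let $\ell(\gamma)$ be the length of $C/C_\gamma$. Since $C$ is noetherian,
$w$ has a positive minimum $\varepsilon$ on the maximal ideal, whose
$\lceil\gamma/\varepsilon\rceil$-th power is contained in $C_\gamma$. Thus
\begin{equation}\label{HS}
\ell(\gamma)=O(\gamma^h)\qquad(\gamma\to\infty).
\end{equation}
Also $\ell(0)=0$ and $\ell(1)\ge1$.

Put $F=\sum u_iX_i^d$. It suffices to find $x\in C^k$ with
\begin{equation}\label{goal}
w(F(x))>d\min_i w(x_i)+\tfrac12 .
\end{equation}
Indeed, if $x_i$ is a coordinate on which $v$ is minimal, we then have
$x_i\ne0$ and $v(F(x)^2)>v(px_i^{2d})$, and the vector $x/x_i$ answers the
question.

Suppose that \eqref{goal} has no solution. As $d$ is a power of $p$, the map
$$(C_\gamma)^k\longrightarrow C_{d\gamma}/C_{d\gamma+1},\qquad
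x\longmapsto F(x),$$
defined on $k$-tuples of elements of $C_\gamma$, is additive. Its target is
killed by $p$, and the map is $C$-linear if we let $f\in C$ act on the target
through $f^d$. This change of structure multiplies lengths by $d^\rho$. By our
assumption, the kernel is contained in $(C_{\gamma+1/(2d)})^k$. Hence
$$k\,\Big(\ell\big(\gamma+\tfrac1{2d}\big)-\ell(\gamma)\Big)
\le d^\rho\big(\ell(d\gamma+1)-\ell(d\gamma)\big).$$
Let $t\ge1$ be an integer. Summing over $\gamma=j/(2d)$ for $0\le j<2dt$, we
find
$$k\,\ell(t)\le d^\rho\big(\ell(dt)+\ell(dt+\tfrac12)\big)
\le2d^\rho\,\ell(dt+1).$$
Define $t_0=1$ and $t_{i+1}=dt_i+1$. Then $t_i\le2d^i$ and
$\ell(t_i)\ge(k/2d^\rho)^i$. Since $k/2d^\rho>d^h$, this contradicts
\eqref{HS}.
\end{proof}

\subsection*{Gluing}

\begin{proof}[Proof of Proposition \ref{approxprop} for $r=1$]
Let $F=\sum a_iX_i^d$ have $N_1$ variables. Rescaling the variables does not
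change the problem. By \ref{balance}, we may therefore assume that for every
$v$ the minimum of the $v(a_i)$ is attained by at least $N_1/d^\delta-2\delta$
indices. Call these indices \emph{minimal} at $v$.

Divide the indices into $R=(4\delta+2)d^\delta$ blocks $I_1,\dots,I_R$, each
of size $L=4d^{2\delta}$, and let $F_j$ be the part of $F$ indexed by $I_j$.
Suppose that exactly $g$ blocks contain more than $2d^\delta$ indices minimal
at $v$. Then
$$LR/d^\delta-2\delta\le gL+2d^\delta R,$$
that is, $g\ge2\delta+1-2\delta/L$. Since $L>2\delta$, we get
$g\ge2\delta+1$. For each of these blocks, Lemma \ref{local} provides an index
$i\in I_j$ and a vector $x\in E^{I_j}$ with $x_i=1$, such that the elements
\begin{equation}\label{open}
x_{i'}\ \ (i'\in I_j),\qquad a_{i'}/a_i\ \ (1\le i'\le N_1),\qquad
F_j(x)^2/(p\,a_i^2)
\end{equation}
belong to $\OO_v$. This is an open condition on $v$. By quasi-compactness
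there is a finite set of triples $(j,i,x)$ such that every $v\in\VV$ satisfies
the condition for triples of this set with at least $2\delta+1$ different
values of $j$.

Choose a model $Y$ on which $\OO_Y+f\OO_Y$ is invertible for each of the
finitely many elements $f$ that occur in \eqref{open} for these triples. We
may then replace $\OO_v$ by the local ring of the centre of $v$ in the
condition. In particular $\LL=\sum a_i\OO_Y$ is invertible.

For a nonempty open set $U\subset Y$, put
$$\KK_j(U)=\big\{x\in\OO_Y(U)^{I_j}:\ 2v(F_j(x))\ge v(p)+2v(\LL)
\text{ for all $v$ with centre in $U$}\big\}.$$
This is a sheaf of $\OO_Y$-modules, because $F_j(fx)=f^dF_j(x)$ and
$F_j(x+x')\equiv F_j(x)+F_j(x')$ modulo $p\LL$. If $U$ is affine and $\LL$ is
generated on $U$ by $a_i$, the defining condition says that
$F_j(x)^2/(pa_i^2)$ is integral over $\OO_Y(U)$. Since integral closure
commutes with localization, $\KK_j$ is a quasi-coherent subsheaf of
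$\OO_Y^{I_j}$, hence coherent.

Define $\varphi_j:\KK_j\to\LL^{\oplus I_j}$ by
$\varphi_j(x)=(a_ix_i)_{i\in I_j}$. The vector $\varphi_j(x)$ is nonzero at a
point $y$ exactly when, for some $i\in I_j$, the element $a_i$ generates
$\LL_y$ and $x_i$ is a unit at $y$. By the choice of $Y$, each point lies in
at least $2\delta+1$ of the open sets $U_j$ of \ref{position}\,(ii). That
lemma gives sections $x^{(j)}\in\Gamma(Y,\KK_j(M))$ such that the
$\varphi_j(x^{(j)})$ have no common zero. Let $x\in E^{N_1}$ be the vector
with blocks $x^{(j)}$. For every $v$ we have
$$\min_i v(a_ix_i^d)=v(\LL(dM))\qquad\text{and}\qquad
2v(F(x))\ge v(p)+2v(\LL(dM)).$$
So $x$ is an approximate zero of order $1/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{approxprop} for $r>1$]
Write $F$ as a sum of $N_1$ forms $F_j$ in disjoint sets of $N_1^{\,r-1}$
variables. By induction, $F_j$ has an approximate zero $x^{(j)}$ of order
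$(r-1)/2$. Put $e_j=F_j(x^{(j)})$. If some $e_j$ vanishes, $F$ has an exact
zero. Otherwise let $z$ be an approximate zero of order $1/2$ of
$\sum e_jZ_j^d$, and let $x$ have blocks $z_jx^{(j)}$. Then $x\neq0$ and
$$v(F(x))\ge\tfrac12v(p)+\min_j v(e_jz_j^d)
\ge\tfrac r2\,v(p)+\min_i v(a_ix_i^d)$$
for all $v$, as required.
\end{proof}

\section{Upper bound for $u_d(E)$: exact zeros}\label{exact}

In this section we prove \ref{diag}\,(ii) and (iii). Let
$T=(T_0,\dots,T_\delta)$ be indeterminates, and let $A[T]_i$ be the module of
forms of degree $i$. Put
$$g=\delta+1,\qquad D=g(d-1),\qquad k=\binom{D+\delta}{\delta},\qquad
R=d^\delta(k+2\delta).$$
Thus $k$ is the rank of $A[T]_D$.

\subsection*{A supply of forms}
For an integer $c\ge0$, consider the following property of $A$.
\begin{enumerate}
\item[$(\mathrm W_c)$] \emph{There are $P_1,\dots,P_R\in A[T]_g$ such that any
$k$ of the forms $P_j^{d-1}$ span a submodule containing $p^cA[T]_D$.}
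\end{enumerate}

\begin{lmm}\label{waring}
\textup{(i)} The ring $A$ satisfies $(\mathrm W_c)$ for an integer $c$
depending only on $d$ and $\delta$.

\textup{(ii)} If $d=p$, there is an algebraic integer $\vartheta$ such that
$[E(\vartheta):E]$ is prime to $p$ and $A[\vartheta]$ satisfies
$(\mathrm W_0)$.
\end{lmm}

\begin{proof}
Take forms $P_1,\dots,P_R$ with indeterminate coefficients. Let $\Theta$ be
the product of the $k\times k$ minors of the matrix of coefficients of the
$P_j^{d-1}$. It is a polynomial with integer coefficients.

Over a field in which $(d-1)!$ is invertible, the $(d-1)$-th powers of forms
of degree $g$ span the forms of degree $D$. Indeed, every monomial of degree
$D$ is a product of $d-1$ monomials of degree $g$, and one applies the
polarization identity. Each minor is therefore a nonzero polynomial over such
a field. So $\Theta\ne0$, and $\Theta$ is nonzero modulo $p$ if $d=p$.

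For (i), choose integer coefficients at which $\Theta$ does not vanish, and
let $c$ be the $p$-adic valuation of its value.

For (ii), choose a prime $f\ne p$ so large that $\Theta$ takes a nonzero value
over $\FF_{p^f}$. Let $\vartheta$ be a root, in an algebraic closure of $E$,
of a monic integral polynomial of degree $f$ that is irreducible modulo $p$.
Then $\Theta$ takes a unit value over the local ring $\ZZ_{(p)}[\vartheta]$,
so $A[\vartheta]$ satisfies $(\mathrm W_0)$. Since $(A,pA)$ is henselian, $A$
contains the henselization of $\ZZ_{(p)}$. Over the fraction field of the
latter, $\vartheta$ generates a Galois extension of degree $f$. Hence
$[E(\vartheta):E]$ is $1$ or $f$.
\end{proof}

\subsection*{Correcting approximate zeros}
Recall that $d=p^a$.

\begin{prp}\label{newton}
Assume that $A$ satisfies $(\mathrm W_c)$, and put $\mu=a+c$. Then every
diagonal form of degree $d$ in $N=R\,N_1^{\,4\mu+2}$ variables over $E$ has a
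nontrivial zero.
\end{prp}

\begin{proof}
Write the form as $\sum_{j=1}^R\sum_i a_{ji}X_{ji}^d$, with $R$ blocks of
equal size. By \ref{approxprop}, the $j$-th block has an approximate zero
$(x_{ji})_i$ of order $2\mu+1$. Put
$$b_{ji}=a_{ji}x_{ji}^d,\qquad \gb_j=\sum_iAb_{ji},\qquad e_j=\sum_ib_{ji}.$$
We may multiply each approximate zero by an element of $E^\times$. By
\ref{balance}, we may thus assume that for every $v$ the minimum of the
$v(\gb_j)$ is attained at least $k$ times. By the definition of an approximate
zero, the module
$$\gc=\sum_j\big(\gb_j+A\,p^{-2\mu-1}e_j\big)$$
satisfies $v(\gc)=\min_jv(\gb_j)$ for all $v$. Choose a model $Y$ on which
$\LL=\gc\OO_Y$ and the $\gb_j\OO_Y$ are invertible. At each point of $Y$, at
least $k$ of the modules $\gb_j$ generate $\LL$.

\smallskip
\emph{Choice of the ample sheaf.} Let
$\psi:\OO_Y^N\to\LL\otimes_AA[T]_D$ send the basis vector of index $(j,i)$ to
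$b_{ji}\otimes P_j^{d-1}$. By $(\mathrm W_c)$ and what precedes, the image of
$\psi$ contains $p^c\LL\otimes_AA[T]_D$.

By \ref{position}\,(i), we may choose $\OO(1)$ with $g=\delta+1$ nonzero
sections $t_0,\dots,t_\delta$ having no common zero. Replacing $\OO(1)$ and
the $t_i$ by a high power, we may assume by Serre's vanishing theorem that
\begin{equation}\label{van}
\HH^1\big(Y,(\ker\psi)(g)\big)=0,\qquad
\HH^q(Y,\LL(i))=0\quad(q>0,\ i>0).
\end{equation}
Put
$$z_j=P_j(t_0,\dots,t_\delta)\in\Gamma(Y,\OO(g)),\qquad
V=\Gamma(Y,\OO(g))^N,\qquad W=\Gamma(Y,\LL(dg)).$$
The $A$-module $W\subset E$ is nonzero and finitely generated.

\smallskip
\emph{The differential.} We claim that the image of the $A$-linear map
$$\partial:V\longrightarrow W,\qquad
\xi\longmapsto\sum_{j,i}b_{ji}z_j^{d-1}\xi_{ji},$$
contains $p^cW$. This map is the composite
$$V\xrightarrow{\ \psi\ }\Gamma(Y,\LL(g))\otimes_AA[T]_D
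\xrightarrow{\ T\mapsto t\ }W.$$
By the first condition in \eqref{van}, the image of the first arrow contains
$p^c$ times its target. The Koszul complex of $t_0,\dots,t_\delta$ gives an
exact sequence
$$0\to\LL(i+1-g)\to\dots\to\LL(i)^{\oplus g}\to\LL(i+1)\to0.$$
For $i\ge g$ its terms are acyclic, so it remains exact on global sections.
Applying this for $g\le i<dg$ shows that the second arrow is surjective. The
claim follows.

\smallskip
\emph{Hensel's lemma.} We look for a zero of the form
$$X_{ji}=x_{ji}\,(z_j+p^{\mu+1}\xi_{ji}),\qquad\xi\in V.$$
By the binomial formula, the equation to be solved is
\begin{equation}\label{eq}
\sum_je_jz_j^d+d\,p^{\mu+1}\,\partial(\xi)+p^{2\mu+2}Q(\xi)=0,
\end{equation}
where $Q(\xi)$ is a $\ZZ$-linear combination of the terms
$b_{ji}z_j^{d-l}\xi_{ji}^l$ with $2\le l\le d$. These terms lie in $W$. The
first sum lies in $p^{2\mu+1}W$, by the definition of $\gc$.

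Let $w_1,\dots,w_q$ generate $W$. Write
$\sum e_jz_j^d=p^{2\mu+1}\sum\alpha_\nu w_\nu$ with $\alpha_\nu\in A$, and
choose $\xi^{(\nu)}\in V$ with $\partial(\xi^{(\nu)})=p^cw_\nu$. For
$\xi=\sum s_\nu\xi^{(\nu)}$, the expression $Q(\xi)$ is a polynomial in
$s=(s_1,\dots,s_q)$ with coefficients in $W$. We may therefore write it as
$\sum Q_\nu(s)w_\nu$ with $Q_\nu\in A[s]$. Since
$d\,p^{\mu+1}p^c=p^{2\mu+1}$, equation \eqref{eq} holds as soon as
$$\alpha_\nu+s_\nu+p\,Q_\nu(s)=0\qquad(1\le\nu\le q).$$
Modulo $p$, this system has the solution $s=-\alpha$, and its Jacobian matrix
is the identity. As the pair $(A,pA)$ is henselian, it has a solution in
$A^q$.

\smallskip
\emph{The zero is nontrivial.} Suppose that all the $X_{ji}$ vanish. Each
block contains an index $i$ with $x_{ji}\ne0$, so every $z_j$ lies in
$p^{\mu+1}\Gamma(Y,\OO(g))$. Then
$p^cW\subset\partial(V)\subset p^{\mu+1}W$. Since $\mu+1>c$, this gives
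$W=pW$, and $W=0$ by Nakayama's lemma. This is absurd.
\end{proof}

\subsection*{End of the proof of Theorem \ref{diag}}
Assertion (ii) follows from \ref{waring}\,(i) and \ref{newton}.

For (iii), take $d=p$ and $E'=E(\vartheta)$ as in \ref{waring}\,(ii). The
domain $A[\vartheta]$ is finite over $A$. It is therefore henselian along $p$,
and $\delta(E'/A[\vartheta])\le\delta$. Proposition \ref{newton} applies to it
with $\mu=1$, and gives $u_p(E')<R\,N_1^6$. Now
$$k\le\frac{(gp)^\delta}{\delta!}\le\frac{(2\delta p)^\delta}{\delta!}
\le(6p)^\delta,\qquad 2\delta\le p^\delta,\qquad16\delta+8\le24^\delta.$$
Hence $R\le(7p^2)^\delta$ and $N_1\le(24p^3)^\delta$. We conclude with the
inequality $7\cdot24^6<3^{20}$. \qed

\section{The Brauer group and arbitrary forms}\label{conseq}

\begin{crl}\label{cor}
Let $A$ and $E$ be as in \ref{delta}, and let $n\ge\delta(E/A)$ be an integer.
Then assertions \textup{(i)--(iv)} of Theorem \ref{main} hold for $E$, with
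$B=(3p)^{20n}$.
\end{crl}

\begin{proof}
The number $\delta(E/A)$ does not change when $E$ is replaced by a finite
extension, so Theorem \ref{diag} applies uniformly to all of these.

Assertion (ii) follows from \ref{diag}\,(iii), since an anisotropic quadratic
form stays anisotropic in an extension of odd degree. Assertion (iii) follows
from \ref{diag}\,(ii) and Lemma \ref{matzri}.

For (i), suppose first that $\alpha$ has period $p$. By \ref{diag}\,(iii)
applied to $E(\mu_p)$, there is an extension $E'/E$ of degree prime to $p$,
containing $\mu_p$, with $u_p(E')<B$. The Merkurjev--Suslin theorem \cite{MS}
says that the $p$-torsion of $\Br(E')$ is the image of $K_2(E')/p$. By Lemma
\ref{matzri}, $\alpha_{E'}$ is therefore the class of a tensor product of
fewer than $B$ symbol algebras of degree $p$. So
$\ind(\alpha)=\ind(\alpha_{E'})$ divides $p^B$. If $\alpha$ has period $p^r$,
then by induction $p\alpha$ is split by an extension of degree dividing
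$p^{(r-1)B}$. Over that extension $\alpha$ is killed by $p$, and the first
case applies.

For (iv) we use Brauer's theorem \cite{Brauer}: if $u_i(F)$ is finite for
$1\le i\le e$, then any $r$ forms of degrees between $1$ and $e$ over $F$ have
a common nontrivial zero, once the number of variables exceeds a bound that
depends only on $r$, $e$ and an upper bound for these $u_i(F)$. Let $F$ be the
fixed field of a $p$-Sylow subgroup of the absolute Galois group of $E$. It is
a filtered union of extensions of $E$ of degree prime to $p$. By
\ref{diag}\,(ii), $u_d(F)$ is bounded in terms of $d$ and $n$ for every power
$d$ of $p$. For a prime $l\ne p$, a polynomial of degree $l$ over $F$ has a
root, since its irreducible factors have $p$-power degree. Every element of
$F$ is thus an $l$-th power, so $u_i(F)=u_d(F)$, where $d$ is the largest
power of $p$ dividing $i$. Brauer's theorem now applies to $F$.
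\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The pair $(A,pA)$ is henselian, because $A$ is a henselian local ring and $p$
lies in its maximal ideal. Let $k$ be the residue field. For $\gp\ni p$,
formula \eqref{GO} applied to $A/\gp$ and to $A$ gives
$$\dim A_\gp+\prk\kappa(\gp)\le\dim A_\gp+\dim(A/\gp)+\dim_p(k)
\le\dim_p(K).$$
Hence $\delta(E/A)\le n$, and \ref{cor} gives (i)--(iv).

Suppose now that $\dim_p(K)$ is infinite, and let $\gp$ be a prime ideal of
height one containing $p$. By \eqref{GO}, first $k$ and then $\kappa(\gp)$
have infinite $p$-dimension, hence infinite $p$-rank. So $\delta(K/A)=\infty$,
and $u_p(K)=\infty$ by \ref{diag}\,(i). Moreover $K(\mu_p)$ has a discrete
valuation whose residue field is finite over $\kappa(\gp)$. For any $r$, we
can thus choose units $u_1,\dots,u_{2r}$ with $p$-independent residues. The
tensor product of the symbol algebras $(u_{2i-1},u_{2i})$ of degree $p$ has
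period $p$. Its index is $p^r$, as this holds over the completion
(\cite{PS1}, proof of Lemma 2.6).
\end{proof}

\section{Appendix: Matzri's lemma}\label{appendix}

The argument below is taken from \cite{Matzri}, \S3 and \S8. We only observe
that it needs nothing more than diagonal forms.

\begin{lmm}[Eliyahu Matzri]\label{matzri}
Let $F$ be a field and $d\ge2$ an integer. Every element of $K_2(F)/d$ is a
sum of at most $u_d(F)$ symbols.
\end{lmm}

\begin{proof}
Let $s>u_d(F)$. We show that $\sum_{i=1}^s\{a_i,b_i\}$ is a sum of $s-1$
symbols modulo $d$. For $x\in F^s$, define
$$c_0=0,\qquad c_i=a_ic_{i-1}+b_ix_i^d.$$
Then $c_s$ is a diagonal form in $x$, so we can choose $x\ne0$ with $c_s=0$.
Let $i_0$ be the first index with $x_{i_0}\ne0$, and let $i_1$ be the first
index after $i_0$ with $c_{i_1}=0$.

Modulo $d$ we have $\{a_{i_0},b_{i_0}\}=\{c_{i_0},a_{i_0}^{-1}\}$. For
$i_0<i\le i_1$ and $w\in F^\times$, bilinearity gives
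$$\{c_{i-1},w\}+\{a_i,b_i\}=\{c_{i-1},w/b_i\}+\{a_ic_{i-1},b_i\}.$$
If $x_i=0$, the last symbol is $\{c_i,b_i\}$. Otherwise it is equal modulo $d$
to $\{y,z\}$, where $y=a_ic_{i-1}$ and $z=b_ix_i^d$ satisfy $y+z=c_i$. By the
Steinberg relation, $\{y,z\}=\{c_i,-z/y\}$ if $c_i\ne0$, and $\{y,z\}=0$ if
$c_i=0$.

We apply this for $i=i_0+1,\dots,i_1$ in turn. Before the last step, the
number of symbols does not change, and the $i$-th one acquires the first entry
$c_i$. At the last step $x_{i_1}\ne0$ and $c_{i_1}=0$, so one symbol
disappears.
\end{proof}

\end{document}
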